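\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Xt}{\widetilde X}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\PD}{PD}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}

\title{On non-smoothable $2$-knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find locally flat $2$-spheres in the $4$-sphere that are not topologically isotopic to smooth ones. Infinitely many have the group of the $2$-twist-spun trefoil, and infinitely many have trivial Alexander module.
\end{abstract}
\maketitle

\section{Introduction}
A note of Ruberman~\cite{R16} uses Taubes' gauge theory on periodic ends~\cite{T} to find smoothly slice knots, with Alexander polynomial $1$, that are not smoothly superslice. By Freedman's theorem such a knot bounds a locally flat disk with group $\Z$, and Ruberman's argument shows that this disk cannot be made smooth. The obstruction is lost when the disk is doubled, since the double is an unknotted sphere. This leaves the closed version of the question. A {\em $2$-knot} is a locally flat $2$-sphere in $S^4$. Call it {\em smoothable} if it is a smooth submanifold for some smooth structure on $S^4$, standard or not. A knot that is topologically isotopic to a smooth one is smoothable.

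\begin{problem}
Is every $2$-knot smoothable?
\end{problem}

Surgery on a $2$-knot $K$ gives a homology $S^1\times S^3$, denoted $X(K)$. By uniqueness of normal bundles~\cite[\S9.3]{FQ}, it has a smooth structure if $K$ is smoothable. The usual obstructions say nothing here, because $X(K)$ has trivial Kirby--Siebenmann invariant and no second homology. We know of no earlier example of a non-smoothable $2$-knot.

\begin{theorem}\label{T:main}
For each of the following groups there are infinitely many non-smoothable $2$-knots with that group:
\begin{enumerate}
\item $\langle a,t\mid a^p=1,\ tat^{-1}=a^{-1}\rangle$, for any odd $p\geq3$;
\item $SL_2(\mathbb F_5)\times\Z$.
\end{enumerate}
In fact, $X(K)$ has no smooth structure for these knots.
\end{theorem}

These are the groups of the $2$-twist spin of the torus knot $T_{2,p}$ and of the $5$-twist spin of the trefoil. The knots in the second family have trivial Alexander module.

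The obstruction is a bound on Casson--Gordon invariants~\cite{CG}. If $\chi$ is a finite order character of the fundamental group of a closed oriented $3$-manifold $Y$, then $r$ copies of $(Y,\chi)$ bound some $(N,\chi)$, and
$$
\sigma(Y,\chi)=\tfrac1r\left(\sign_\chi N-\sign N\right).
$$
Here $\sign_\chi$ is the signature with coefficients in $\C_\chi$. The manifold $N$ may be topological~\cite[\S14B]{Wall}.

We write $e$ for the Euler characteristic. Say that a closed, connected, oriented topological $4$-manifold $X$ has {\em type $p$} if $e(X)=0$ and $X$ comes with a surjection $\pi_1X\to\Z$ whose kernel $C$ is cyclic of order $p$. Let $\Xt$ be the infinite cyclic cover, so that $\pi_1\Xt=C$. A {\em cross-section} is a closed, connected, locally flat $Y^3\subset\Xt$ separating the two ends, oriented as the boundary of the negative side. For a character $\chi$ of $C$, put $\sigma(X,\chi)=\sigma(Y,\chi)$. We check in Lemma~\ref{L:top} that this does not depend on $Y$.

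\begin{theorem}\label{T:bound}
Let $X$ be a smooth manifold of type $p$, with $p\geq3$ odd. Then $C$ has non-trivial characters $\chi$ and $\chi'$ such that
$$
\sigma(X,\chi)\leq 6-\frac8p\qquad\text{and}\qquad\sigma(X,\chi')\geq-6+\frac8p.
$$
In particular, if $p=3$ then $|\sigma(X,\chi)|\leq 10/3$ for every $\chi$.
\end{theorem}

Casson--Gordon invariants of $2$-knots were introduced by Ruberman~\cite{R83}. The topological half of our argument is close to the constructions, by Weinberger~\cite{W} and Ruberman~\cite{R90}, of $4$-manifolds and knot complements that fiber only up to homotopy; see also~\cite{H}. The new ingredient is Theorem~\ref{T:bound}. For compact cobordisms, instanton dimension formulas were used to constrain such invariants by Fintushel--Stern, Mati\'c and Ruberman~\cite{FS,M,R88}, and Furuta~\cite{Fu} studied instantons on the cylinder over a lens space. We have no control over the smooth cross-sections of $\Xt$, so we use Taubes' methods to work on all of $\Xt$. We show that a sequence of charge one instantons must break at a non-trivial flat connection. The reason is a mod $p$ version of Donaldson's observation~\cite{D86} that cohomology classes of a $4$-manifold extend over its moduli space.

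\section{The examples}
We begin with the algebraic topology of $\Xt$.

\begin{lemma}\label{L:top}
Let $X$ have type $p$. Then $H^i(\Xt;\C_\chi)=0$, unless $\chi$ is trivial and $i=0,3$. The class of a cross-section $Y$ generates $H_3(C;\Z)$, and $\sigma(Y,\chi)$ is independent of $Y$.
\end{lemma}
\begin{proof}
Some finite cover of $X$ has $\pi_1=\Z$ and $e=0$, and so is homeomorphic to $S^1\times S^3$~\cite[\S10.7]{FQ}. Hence $\Xt$ is the quotient of $S^3\times\R$ by a free action of $C$ preserving the orientation and the ends. This gives the first claim. The class $[Y]$ generates $H_3(\Xt)\cong H^1_c(\Xt)\cong\Z$, and this group maps onto $H_3(C)$ because $\pi_2\Xt=0$.

Two cross-sections can be made disjoint by a covering translation that acts trivially on $C$. The region between them has vanishing intersection form, twisted or not, because $\Xt$ does. So their Casson--Gordon invariants agree.
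\end{proof}

We use two known facts. The first is the satellite formula; compare~\cite{L}. Let $Y$ be obtained from $Y^0$ by replacing a neighborhood of a curve $\gamma$ with the exterior of a knot $J$ in a homology sphere, so that the longitude of $J$ is glued to the meridian of $\gamma$. There is a degree one homology equivalence $f\colon Y\to Y^0$, and
\begin{equation}\label{E:sat}
\sigma(Y,f^*\chi)=\sigma(Y^0,\chi)+\sigma_J(\chi(\gamma)).
\end{equation}
Here $\sigma_J$ is the Tristram--Levine signature, which is the Casson--Gordon invariant of $0$-surgery on $J$, and $\sigma_J(1)=0$. (Glue the cylinders on $Y^0$ and on the $0$-surgery along a solid torus. All second homology of this cobordism, twisted or not, comes from its boundary.)

The second is the plus construction of Freedman and Quinn~\cite[Theorem 11.1A]{FQ}, in the following case. Let $V$ be a compact connected $4$-manifold, and let $P\subset\pi_1V$ be a perfect normal subgroup with finite quotient $\Gamma$. Then there is a compact topological $4$-manifold $V^+$ with the same boundary and with $\pi_1V^+=\Gamma$. There is also a map $V\to V^+$, rel boundary, that induces the quotient map on $\pi_1$ and an isomorphism on homology with $\Z[\Gamma]$ coefficients.

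\begin{proof}[Proof of Theorem~\ref{T:main}, assuming Theorem~\ref{T:bound}]
Let $Y^0=S^3/\Gamma$ be a spherical space form, and let $\gamma\subset Y^0$ represent an element of odd order $p\geq 3$. Let $J=nT_{2,p+2}$ be a connected sum of torus knots, where negative $n$ means the mirror image. Form $Y$ as above.

The $p$-fold branched cover of $J$ is a sum of Brieskorn homology spheres. So the $p$-fold cyclic cover of its exterior is a homology solid torus, and the $\Gamma$-cover of $Y$ is a homology sphere. Thus $P=\ker(\pi_1Y\to\Gamma)$ is perfect. Let $h$ be an orientation preserving diffeomorphism of $Y$ that preserves $P$, and use it to glue together the two boundary components of $(Y\times I)^+$. The result is a closed topological manifold $X$ with $e(X)=0$ and $\pi_1X=\Gamma\rtimes_h\Z$.

If a loop normally generates $\pi_1X$, then surgery on it gives a simply connected manifold with $e=2$. This is $S^4$, by Freedman's theorem~\cite{FQ}. The belt sphere of the surgery is a $2$-knot $K$ with group $\pi_1X$ and with $X(K)=X$.

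For (1), let $Y^0$ be $p$-surgery on the unknot and $\gamma$ a meridian, so that $Y$ is $p$-surgery on $J$. Since $J$ is invertible, we can choose $h$ to act by $-1$ on $\Gamma=\Z/p$. Then $\pi_1X$ is the required group, and it is normally generated by $t$. The manifold $X$ has type $p$, and $Y$ is a cross-section. The signature of $T_{2,p+2}$ is negative at every $p$-th root of unity other than $1$. By~\eqref{E:sat}, $\sigma(X,\chi)\to-\infty$ as $n\to\infty$, for every non-trivial $\chi$. So for large $n$, Theorem~\ref{T:bound} shows that $X$ has no smooth structure. The numbers $|\sigma(X,\chi)|$ distinguish infinitely many of these manifolds.

For (2), let $Y^0$ be the Poincar\'e sphere, so that $\Gamma=SL_2(\mathbb F_5)$. Take $\gamma$ of order $3$ and $h=\mathrm{id}$. The group $\Gamma\times\Z$ is normally generated by $(g,1)$ for any non-central $g\in\Gamma$. Let $C=\langle\gamma\rangle$. The $40$-fold cover $X'$ of $X$ with group $C\times\Z$ has type $3$, and the corresponding cover $Y'$ of $Y$ is a cross-section.

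The normalizer of $C$ has order $12$. Hence the preimage of $\gamma$ in $S^3/C$ has four components of degree one and twelve of degree three. A non-trivial character $\chi$ of $C$ takes the values $e^{\pm2\pi i/3}$ on the former and $1$ on the latter. The invariant of $S^3/C$ is $\pm1/3$~\cite{CG}, and $\sigma_{T_{2,5}}(e^{\pm2\pi i/3})=-4$. So~\eqref{E:sat} gives
$$
\sigma(X',\chi)=\pm\tfrac13-16n.
$$
For $n\neq0$ the manifold $X'$ has no smooth structure, and therefore neither has $X$. All subgroups of order $3$ in $\Gamma$ are conjugate, so $|\sigma(X',\chi)|$ is an invariant of $X$. Again we have infinitely many knots.
\end{proof}

When $p=3$, the first family has $|\sigma(X,\chi)|=|4n\pm\frac13|$, which exceeds $10/3$ for every $n\neq0$. So the simplest example comes from $3$-surgery on $T_{2,5}$. The mapping torus of $h$ is a smooth manifold with the same twisted homology and the same cross-section as $X$. As in~\cite{R16}, what cannot be done smoothly is to kill the rest of the fundamental group.

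\section{Instantons on periodic ends}
From now on $X$ is smooth, of odd type $p\geq3$. Taubes assumes that the ends carry no non-trivial flat connections, and he also restricts the homology of a cross-section. We therefore prove the decay estimate and the index formula that we need.

Passing to a finite cyclic cover does not change $\Xt$, so we may assume $\pi_1X=C\times\Z$. Choose a lift $\tau\colon\Xt\to\R$ of a smooth map $X\to\R/\Z$ whose integer levels $Y_j=\tau^{-1}(j)$ are regular and connected. Write $\Xt[i,j]=\tau^{-1}[i,j]$, and similarly $\Xt_{\geq j}$ and $\Xt_{\leq j}$. After a further cover, $\pi_1\Xt[0,1]\to C$ is onto. Since homotopies and homologies are compact, there is an integer $k\geq 4$ with two properties:
\begin{enumerate}
\item[(a)] the kernel of $\pi_1\Xt[0,2]\to C$ dies in $\Xt[-k+1,k-1]$;
\item[(b)] the restriction $H^i(\Xt[-k,k];\C_\chi)\to H^i(\Xt[0,2];\C_\chi)$ is zero whenever $H^i(\Xt;\C_\chi)=0$.
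\end{enumerate}

Lift a metric from $X$. We allow it to be changed in a fixed small ball $B\subset\Xt[0,1]$, and our constants will be uniform for small changes. An {\em instanton} is an anti-self-dual $SU(2)$ connection with finite energy $\En(A)=\frac1{8\pi^2}\int\operatorname{tr}(F_A\wedge F_A)$. The flat connections on $\Xt$ are $\alpha_\chi=\chi\oplus\chi^{-1}$, and we write $\theta$ for the trivial one. The adjoint bundle of $\alpha_\chi$ is $\R\oplus\C_{\chi^2}$. Since $p$ is odd, $\chi^2$ is non-trivial whenever $\chi$ is.

\begin{lemma}\label{L:decay}
There are positive constants $\varepsilon$, $\delta_0$ and $c_l$ with the following property. Let $A$ be an instanton on $\Xt_{\geq j}$ or $\Xt_{\leq j}$ with $\En(A)\leq\varepsilon$. Then, where $|\tau-j|\geq2k$, it is gauge equivalent to $\alpha_\chi+a$ for some $\chi$, with
$$
|\nabla^la|\leq c_l\,\En(A)^{1/2}e^{-\delta_0|\tau-j|}\qquad(l\geq0).
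$$
\end{lemma}
\begin{proof}
First suppose $A$ is defined on $\Xt[-k,k]$, and that the $L^2$ norm $\eta$ of its curvature there is small. In the interior, the curvature and its covariant derivatives are $O(\eta)$~\cite[\S2.3]{DK}. Choose generators of $\pi_1\Xt[0,2]$, one of which, $g$, maps to a generator of $C$. By (a), in the larger region $g^p$ is null-homotopic and the other generators are homotopic to powers of $g$. The holonomy of $A$ satisfies these relations up to $O(\eta)$, so it is within $O(\eta)$ of a representation of $C$. Patching radial gauges over a fixed finite cover gives $A=\alpha_\chi+a$ on $\Xt[0,2]$, where $a$ and its derivatives are $O(\eta)$.

Apply this to each translate of $\Xt[0,2]$. The fundamental group of each overlap maps onto $C$. So consecutive flat connections are isomorphic, and the transition function is within $O(\eta)$ of a parallel automorphism. Such an automorphism extends over $\Xt$. Correcting by these automorphisms and interpolating, we get a single gauge in which all the local estimates hold.

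Take the case of $\Xt_{\geq j}$, and let $u_i$ be the energy on $\Xt_{\geq i}$. By Stokes' theorem, $u_i$ is the Chern--Simons integral of $a$ over $Y_i$, which has no linear term. Hence
$$
u_{i+2k}\leq u_i\leq c\,(u_{i-2k}-u_{i+2k})
$$
for a constant $c$. It follows that $u_i$ decays geometrically, and the local estimates give the lemma.
\end{proof}

Now let $G$ be an oriented Riemannian $4$-manifold that is, outside a compact set, a finite union of halves of $\Xt$. By the lemma, an instanton on $G$ has a flat limit on each end. We consider the deformation complex
$$
\Omega^0\xrightarrow{\ d\ }\Omega^1\xrightarrow{\ d^+\ }\Omega^+
$$
in Sobolev spaces with weight $e^{\delta|\tau|}$, and denote the weighted $L^2$ space by $L^2_\delta$.

We recall the criterion that Taubes obtains from the Fourier--Laplace transform~\cite[\S\S3--4]{T}. Suppose that an elliptic complex on $X$ becomes exact when twisted by any character $z$ of $\Z$ with $|z|=e^{\pm\delta}$. Then its lift to $\Xt$ is exact with weight $e^{\pm\delta\tau}$, and an elliptic complex on $G$ that is modeled on it over the ends is Fredholm in $L^2_\delta$. Moreover, if the twisted complex is exact for one $z$, then it is exact outside a discrete subset of $\C^*$.

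Our $X$ has a $C$-cover homeomorphic to $S^1\times S^3$. So $X$ is a rational homology $S^1\times S^3$, and its cohomology twisted by any non-trivial character $(\chi,z)$ vanishes. By Hodge theory, the twisted deformation complex is exact when $|z|=1$ and $(\chi,z)\neq(1,1)$. Thus the criterion applies to the deformation and de Rham complexes for all small $\delta>0$. We fix a sufficiently small $\delta<\delta_0$, and write $\ind_\delta=\dim H^1-\dim H^0-\dim H^+$.

\begin{lemma}\label{L:flat}
Let $G$ be connected, with $r\geq1$ ends. Let $\psi$ be a unitary character of $\pi_1G$ that restricts on each end to a character of $C$. The complex index with coefficients in $\C_\psi$ is
$$
\ind_\delta(\psi)=\begin{cases}
\frac r2-\frac12(e(G)+\sign G)&\text{if $\psi$ is trivial,}\\[2pt]
-\frac12(e(G)+\sign_\psi G)&\text{if $\psi$ is non-trivial on every end.}
\end{cases}
$$
In both cases the cokernel of $d^+$ has dimension $b^+(G;\C_\psi)$.
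\end{lemma}
\begin{proof}
All cohomology groups and Betti numbers have coefficients in $\C_\psi$. By Mayer--Vietoris, the $C$-cover of a half of $\Xt$ has finitely generated homology. Its chain complex is therefore equivalent to a finite complex of finitely generated projective $\Z[C]$-modules. These become free over $\C[C]$, by Swan's theorem~\cite{S}. So the Betti numbers of $G$ are finite, and their alternating sum $e(G)$ does not depend on $\psi$.

If $H^i(\Xt)=0$, then $H^i(\Xt_{\geq j})$ injects into $H^i(Y_j)$. By (b), the direct limit of these groups as $j\to\infty$ is zero, and the same holds for the negative half. The exact sequence relating $H^*_c(G)$, $H^*(G)$ and the cohomology of the ends now gives $H^2_c(G)\cong H^2(G)$. It also shows that $\dim H^1_c(G)$, which is $b_3$ by duality, equals $b_1+r-1$ in the first case and $b_1$ in the second. So the stated formulas both say that $\ind_\delta(\psi)=\dim H^1_c(G)-b^+$.

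We claim that $H^i_c(G)$ is isomorphic to the $L^2_\delta$ de Rham cohomology for $i=1,2$. By (b), a closed $L^2_\delta$ form is exact on a band in each end. So it is cohomologous to the sum of a compactly supported closed form and closed forms supported on the ends. Each of the latter, extended by zero to $\Xt$, has a primitive in the weighted space. Cutting off this primitive proves surjectivity. Injectivity for $i=2$ follows from $H^2_c\cong H^2$. For $i=1$ it holds because a parallel $L^2_\delta$ section over an end is zero.

If $a$ is in the weighted space and $d^+a=0$, then $da=0$ by Stokes' theorem. So the deformation complex has $H^1=H^1_c(G)$, and clearly $H^0=0$. The cokernel of $d^+$ is dual to the space $\mathcal H^+$ of closed self-dual forms in $L^2_{-\delta}$. On $X$, the operator $d^+(d^+)^*$ is invertible for every unitary twist, including the trivial one, and hence for all nearby twists. So its kernel on $G$ is the same for all weights in $[-\delta,\delta]$, and $\mathcal H^+\subset L^2_\delta$.

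If $\omega\in L^2_\delta$ is a closed $2$-form, we can now write $\omega^+=h+d^+a$ with $h\in\mathcal H^+$. Then $\omega-h-da$ is closed and anti-self-dual. Thus $\mathcal H^+$ is a maximal positive subspace of $H^2_c(G)$, and has dimension $b^+$.
\end{proof}

The based moduli space has expected dimension $\ind_\delta(A)$; see~\cite[\S\S7--8]{T}. The expected dimension $\ind(A)$ of the moduli space itself is obtained by subtracting the dimension of the stabilizer of each limit. This is $3$ for $\theta$, and $1$ for the other $\alpha_\chi$.

\begin{lemma}\label{L:index}
Let $G$ be $\Xt$ or $\Xt\,\#\,\overline{\mathbb{CP}}{}^2$. Let $A$ be an instanton on $G$ with limit $\theta$ on the negative end and $\alpha_\chi$ on the positive end. If $\chi$ is trivial, then $\En(A)\in\Z$ and $\ind(A)=8\En(A)-3$. Otherwise $A$ is irreducible, $\En(A)\in\frac1p\Z$, and
$$
\ind(A)=8\En(A)-2-\sigma(X,\chi^2).
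$$
\end{lemma}
\begin{proof}
When both limits are trivial, the energy is a relative Chern number. In general both limits become trivial on the $p$-fold cover. If $A$ preserves a splitting $L\oplus L^{-1}$, then both limits are determined by the component of $c_1(L)$ in $H^2(\Xt;\Z)=\Z/p$, so they agree.

For any manifold with periodic ends as above, and any connection with flat limits, consider
$$
\ind_\delta(A)-8\En(A)+\tfrac32(e(G)+\sign G).
$$
This vanishes on closed manifolds, by the index theorem. By excision (\cite[\S4]{GL}, \cite[\S7.1]{DK}) and Novikov additivity, it depends only on the ends and the limits. It is additive under disjoint union, so we can compute the contribution of an end from any example.

Choose a connected $N$ with $\partial(N,\chi)=r(Y_0,\chi)$, and attach $r$ copies of $\Xt_{\geq0}$. This changes no signature, because the intersection forms of $\Xt$ vanish. Apply Lemma~\ref{L:flat} to the flat bundle $\R\oplus\C_{\chi^2}$. We find that a positive end with limit $\alpha_\chi\neq\theta$ contributes $\frac12-\sigma(X,\chi^2)$. In the same way, either kind of end with limit $\theta$ contributes $\frac32$. The lemma follows, since $e(G)+\sign G=0$ for the two manifolds in question.
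\end{proof}

On either of these manifolds, all irreducible instantons are regular for a generic metric in $B$. This is the argument of Freed and Uhlenbeck (\cite{FU}, \cite[\S4.3]{DK}). If transversality for variations supported in $B$ fails at a non-flat $A$, then $A$ is reducible on an open set. By unique continuation it is reducible on the universal cover. Its holonomy then normalizes a circle, and lies in that circle because $p$ is odd. We call such a metric {\em generic}.

\section{The signature bound}
\begin{proof}[Proof of Theorem~\ref{T:bound}]
Replacing $\tau$ by $-\tau$ changes the sign of $\sigma(X,\chi)$, so it is enough to prove the first inequality. (The statement for $p=3$ follows because conjugate characters have the same invariant.) Suppose then that
\begin{equation}\label{E:assume}
\sigma(X,\chi)>6-8/p\qquad\text{for all non-trivial }\chi.
\end{equation}
We will construct an oriented null-bordism that contradicts Lemma~\ref{L:top}.

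Fix a generic metric on $\Xt$. For $m>1$, let $G_m$ be the blow-up of $\Xt$ at an interior point of $\Xt[m,m+1]$, with exceptional sphere $\Sigma$. The purpose of the blow-up is to let us compute a degree without any gluing theory. We keep the notation $\tau$, and use the same metric on the blown-up block for every $m$. Change the metric in $B$, by an amount that tends to zero as $m\to\infty$, so that it is generic on $G_m$. Let $M_m$ be the moduli space of instantons on $G_m$ with energy one and trivial limits. Its irreducible part is a smooth $5$-manifold.

Write $\En_j(A)$ for the energy of $A$ on $\{\tau\leq j\}$. Choose a positive $c<\min(\varepsilon,\frac12)$ so small that an instanton with energy at most $c$ on the blown-up block is $C^1$-close to the trivial connection near $\Sigma$. We may assume that $c$ is a regular value of $\En_0$ and $\En_{m+1}$ on the irreducible part of $M_m$, for every $m$.

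\medskip\noindent{\em Step 1: no energy escapes.}
Let $A_i\in M_{m_i}$, where $m_i$ is constant or tends to infinity. Suppose that $\En_0(A_i)\leq c\leq\En_b(A_i)$ for a fixed $b$. By Uhlenbeck compactness, a subsequence converges on compact sets, away from bubble points, to an instanton $A$ on $G_m$ or on $\Xt$.

Apply Lemma~\ref{L:decay} to $\Xt_{\leq0}$. It shows that $A$ has limit $\theta$ on the negative end, and that no energy escapes along that end. If there is a bubble, it absorbs all the energy, and $A=\theta$. If not, then $c\leq\En(A)\leq1$. Suppose that $\En(A)<1$. By Lemma~\ref{L:index}, $A$ is irreducible, its other limit is some $\alpha_\chi\neq\theta$, and $\En(A)\leq1-1/p$. Then~\eqref{E:assume} gives
$$
\ind(A)\leq8(1-1/p)-2-\sigma(X,\chi^2)<0,
$$
which is impossible for a generic metric. So $\En(A)=1$. When $m_i$ is constant, the uniform decay in Lemma~\ref{L:decay} now gives convergence in $M_m$.

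\medskip\noindent{\em Step 2: a compact piece of the moduli space.}
Put
$$
M'=\{A\in M_m:\ \En_0(A)\leq c\leq\En_{m+1}(A)\}.
$$
Its two boundary faces $\{\En_0=c\}$ and $\{\En_{m+1}=c\}$ are disjoint, by unique continuation. Step 1, with $b=0$ and $m_i\to\infty$, shows that for large $m$ every instanton in the first face has energy less than $c$ on the blown-up block. So the instantons in both faces are close to trivial near $\Sigma$.

There is exactly one reducible $A_0$ in $M_m$. Indeed, its line bundle must have $c_1=\pm\PD[\Sigma]$. That bundle has an anti-self-dual connection by Lemma~\ref{L:flat}, and the connection is unique because $H^1(G_m;\R)=0$. Its curvature is not small on $\Sigma$, so $\En_{m+1}(A_0)>c$. On $\Xt_{\leq m}$ it is given by an abelian connection form. After multiplying that form by $\varepsilon^{1/2}$ we may apply Lemma~\ref{L:decay}, and we find that $\En_0(A_0)\to0$ as $m\to\infty$. Fix a large $m$, so that $A_0$ lies in the interior of $M'$, and write $G=G_m$. After a perturbation supported near $A_0$, as in~\cite{D83}, a neighborhood of $A_0$ is a cone on $\mathbb{CP}^2$.

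By Step 1, $M'$ is compact apart from bubbling. So we can choose $n$ such that all of its instantons are close to trivial near the boundary of $Q=G[-n,n]$, and all bubble points lie well inside $Q$.

To remove the bubbling, let $\nu_A$ be the energy measure of $A$, which has mass one. Let $\phi\colon\R\to[0,1]$ be a smooth function, equal to $1$ near $0$ and supported in $[-1,1]$. For small $\lambda>0$ put
$$
q(A)=\iint\phi\bigl(\operatorname{dist}(y,y')/\lambda\bigr)\,d\nu_A(y)\,d\nu_A(y').
$$
This tends to $1$ along any bubbling sequence. Let $s$ be a number near $\frac12$ that is a regular value of $q$ on $M'$ and on its faces. Let $M$ be the set $M'\cap\{q\leq s\}$, with the open cone removed. This is a compact $5$-manifold with corners, and
$$
\partial M=Z\cup Z'\cup S\cup\mathbb{CP}^2.
$$
Here $Z$, $Z'$ and $S$ are the faces $\En_0=c$, $\En_{m+1}=c$ and $q=s$. Thus $\partial S=\partial Z\sqcup\partial Z'$.

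As $\lambda\to0$, any sequence of instantons with $q=s$ must bubble. So for small $\lambda$, each $A\in S$ has nearly all its energy near one point. We get a continuous map $x\colon S\to Q$ by taking the center of mass of $\nu_A|_Q$ in a Euclidean embedding of $Q$ and projecting back to $Q$. Outside a ball of fixed small radius about $x(A)$, the connection $A$ is as close as we like to $\theta$ on $Q$. Since $0<c<1$, the map $x$ takes $\partial Z$ into a thin collar of $Y_0$, and $\partial Z'$ into a thin collar of $Y_{m+1}$.

\medskip\noindent{\em Step 3: the universal bundle.}
Let $\E\to M\times G$ be the universal $SO(3)$ bundle. Suppose that a family of connections is close to trivial over a compact connected region. Two trivializations in which a connection is small, and which agree at one point, are close everywhere in the region. So over that region $\E$ is identified, canonically up to homotopy, with a bundle pulled back from the parameter space.

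This applies to the whole family $M$ near each component of $\partial Q$, and has two consequences. First, $\E$ descends to $M\times\overline Q$, where $\overline Q$ is obtained by collapsing each component of $\partial Q$ to a point. Second, the family extends over a closed manifold made by capping off $Q$. By excision, the index bundles for $G$ and for this closed manifold differ by multiples of oriented $3$-plane bundles. Donaldson's orientability theorem~\cite{D87} for closed manifolds therefore shows that $M$ is orientable. We orient it.

Over $S\times\overline Q$, the bundle $\E$ is identified with the pull-back of a bundle $\mathbb B\to S$, outside a tubular neighborhood of the graph of $x$. The difference of their Pontryagin classes is a multiple of the Thom class $U$ of the graph. The multiple can be read off on each fiber, where the charge is one. So
\begin{equation}\label{E:graph}
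p_1(\E)=p_1(\mathbb B)-4U\qquad\text{on }S\times\overline Q.
\end{equation}

\medskip\noindent{\em Step 4: the degree of $x$.}
Let $d$ be the degree of $x$ over the connected region between the collars of $Y_0$ and $Y_{m+1}$. Consider the class $\mu(\Sigma)=-\frac14p_1(\E)/[\Sigma]$. The instantons in $Z\cup Z'$ are close to trivial on $\Sigma$, so this class lifts to $H^2(M,Z\cup Z';\Q)$. The description of $\E$ that gave~\eqref{E:graph} shows that the lift restricts to $x^*\PD[\Sigma]$ on $(S,\partial S)$. Its square there is $-d$. On the link of $A_0$ it is a generator of $H^2(\mathbb{CP}^2;\Z)$~\cite[\S5.1]{DK}, with square $\pm1$. The sum of these numbers is zero, so $d=\pm1$. Taking boundaries, we obtain
\begin{equation}\label{E:degree}
x_*[\partial Z]=\pm[Y_0]\in H_3(Q;\Z).
\end{equation}

\medskip\noindent{\em Step 5: the contradiction.}
Let $\xi\in H^1(Q;\Z/p)$ be pulled back from a generator of $H^1(C;\Z/p)$, and let $\beta$ be the Bockstein. By Lemma~\ref{L:top}, $\langle\xi\cup\beta\xi,[Y_0]\rangle$ is a unit in $\Z/p$. The Poincar\'e dual of $\xi$ lies in $H_3(Q,\partial Q;\Z/p)=H_3(\overline Q;\Z/p)$, so we can form
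$$
\zeta=p_1(\E)/\PD(\xi)\in H^1(Z;\Z/p).
$$
By~\eqref{E:graph}, its restriction to $\partial Z$ is $\pm4x^*\xi$. Since $Z$ is a compact oriented $4$-manifold, \eqref{E:degree} gives
$$
0=\langle\zeta\cup\beta\zeta,[\partial Z]\rangle=\pm16\,\langle\xi\cup\beta\xi,[Y_0]\rangle\in\Z/p.
$$
This is false because $p$ is odd. So~\eqref{E:assume} cannot hold.
\end{proof}

The obstruction depends only on the infinite cyclic cover, and this leads to a second application.

\begin{corollary}
If $m>1$ is not divisible by $30$, then there is a locally linear action of $\Z/m$ on $S^4$, with fixed set a $2$-sphere, that is not smooth in any smooth structure.
\end{corollary}
\begin{proof}
Take $X$ from the second family in the proof of Theorem~\ref{T:main}, with $n\neq0$. Form the knot $K$ using a loop $(g,1)$, where the image of $g$ in $A_5$ has prime order not dividing $m$. The $m$-fold branched cover of $K$ is obtained from the $m$-fold cyclic cover $X_m$ by surgery on the loop $(g^m,m)$. Since $g^m$ is not central, the branched cover is simply connected, and so it is $S^4$. Surgery on the fixed sphere of the covering action gives $X_m$. This manifold has the same infinite cyclic cover as $X$, so it has no smooth structure either. Hence the fixed sphere is not smoothable.
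\end{proof}

The groups in Theorem~\ref{T:main} are also groups of smooth knots, and our argument depends on the finiteness of their commutator subgroups. We do not know whether there is a $2$-knot whose group alone prevents it from being smoothable.

\end{document}
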